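\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\step}[1]{\par\medskip\noindent Step #1.\par\smallskip}

\begin{document}

\title[finite time limits]{\bf Gromov--Hausdorff convergence of K\"ahler Ricci flow at finite time singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a K\"ahler Ricci flow on a compact manifold has bounded diameter up to any finite singular time, and that it has a unique Gromov--Hausdorff limit there. No assumption on curvature or volume is made. If the limiting class is pulled back from a K\"ahler class by a contraction onto a normal space $Y$, which is always so for a rational initial class, then the limit is homeomorphic to $Y$, as conjectured by Song and Tian. The main tool is a first moment bound for the conjugate heat kernel, with distance measured at the later time.
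\end{abstract}
\maketitle

\section{Statement of results and proofs}

In \cite{Z}, Q. S. Zhang established the $\kappa$ non-inflating property of Ricci flow by an argument with two halves. An integral of the heat kernel, taken with the metric of the later time, is bounded from above because the volume element can hardly increase. A lower bound for the kernel then turns this into an upper bound for the volume of a ball.

Here we show that on a K\"ahler manifold the heat kernel also controls distance, and we apply this to finite time singularities. In the analytic minimal model program of Song and Tian \cite{ST2}, a K\"ahler Ricci flow on $X$ is expected to have bounded diameter up to a finite singular time. It is also expected to converge there to a metric space homeomorphic to the target of the associated contraction $X\to Y$. See the survey \cite{T}.

When $Y$ is a point this follows from Perelman's estimates \cite{SeT}. Blow-downs of divisors to points were treated in \cite{SW}, and projective bundles in \cite{SSW}. When the total volume stays away from zero, Guo, Phong, Song and Sturm \cite{GPSS} proved the diameter bound and convergence along subsequences. For more recent progress see \cite{JST}, the paper \cite{JS} on Fano bundles, and \cite{CCHZ}, \cite{XZ} on surfaces. For Ricci flow in real dimension three the diameter bound is due to Fang and Li \cite{FL}. To our knowledge, in general dimension the diameter bound was open when the volume collapses, and the uniqueness and the topology of the limit were open whether or not it collapses. We settle these questions.

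We first fix the notation. Let $X$ be a compact connected K\"ahler manifold of complex dimension $n$, and let
\[
\partial_t\omega_t=-\Ric(\omega_t),\qquad t\in[0,T),\quad T<\infty .
\]
Put $g(t)=2\omega_t(\cdot,J\cdot)$. With this normalization $\partial_tg=-2\Ric$, the Laplacian is $\Delta=\tr_\omega\ddb$, the scalar curvature is $R=\tr_\omega\Ric(\omega)$, and $|\nabla w|^2=|\bar\partial w|^2_\omega$ for real $w$. We write $d_t$, $B(x,r,t)$ and $dV_t$ for the distance, balls and volume element of $g(t)$. Let $\Box=\partial_t-\Delta$ and $\Lambda=\sup R^-(\cdot,0)$, so that $R\ge-\Lambda$ at all times. The limiting class and its numerical dimension are
\[
\alpha=\lim_{t\to T}[\omega_t],\qquad m=\max\{j \ | \ \alpha^j\cdot[\omega_0]^{n-j}>0\}.
\]
Let $G(z,s;x,t)$, $s<t$, be the fundamental solution of the conjugate heat equation. The measures $d\nu_{x,t;s}=G(\cdot,s;x,t)\,dV_s$ have mass one, and for smooth $w$,
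\be\label{duh}
w(x,t)-\int_X w(\cdot,s)\,d\nu_{x,t;s}=\int_s^t\!\!\int_X\Box w\,d\nu_{x,t;\sigma}\,d\sigma .
\ee

\begin{definition}
Let $t_i\to T$. We say that $(x_i,t_i)$ converges to a family of probability measures $\mu=(\mu_s)_{0\le s<T}$ if $G(\cdot,\cdot;x_i,t_i)$ converges to the density of $\mu$ in $C^\infty_{loc}(X\times[0,T))$. Let $Z$ be the set of all such limits, with the $C^\infty_{loc}$ topology. For $\mu,\mu'\in Z$ set
\[
W_s(\mu,\mu')=\sup_w\int_X w\,d(\mu_s-\mu'_s),\qquad d_T(\mu,\mu')=\sup_{s<T}W_s(\mu,\mu'),
\]
where $w$ runs over the functions that are $1$-Lipschitz for $g(s)$.
\end{definition}

\noindent{\it Remark. This is a version of Bamler's singular time slice \cite{B2}. It makes sense for any compact Ricci flow. The point is to show that $d_T$ is finite and that $Z$ accounts for all of $(X,g(t))$.}
\medskip

The theorem below draws on several known tools. Part (a) combines the kernel bound of \cite{Z} with a variant of a familiar potential from \cite{TZ}, Nash's way of bounding a moment by an entropy \cite{N}, and estimates of Perelman \cite{P} and Bamler \cite{B1}. In part (b) we separate points of the limit by holomorphic functions, a strategy taken from Donaldson and Sun \cite{DS} and Song \cite{S}. The conjugate heat kernel replaces their use of tangent cones.

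\begin{theorem}\label{main}
(a). For all $x\in X$ and $0\le s<t<T$,
\be\label{moment}
\int_X d_t(x,z)\,d\nu_{x,t;s}(z)\le C_0\sqrt{t-s},\qquad C_0=3(n+\Lambda T).
\ee
The diameter of $(X,g(t))$ is bounded on $[0,T)$. The space $(Z,d_T)$ is a compact metric space, and $(X,g(t))$ converges to it in the Gromov--Hausdorff sense as $t\to T$. For $0<r<1$ it can be covered by $Cr^{-2m}$ balls of radius $r$.

(b). Suppose $\alpha=[\pi^*\omega_Y]$, where $\pi:X\to Y$ is a holomorphic map with connected fibers onto a normal compact K\"ahler space $(Y,\omega_Y)$. Then there is a metric $d_Y$ on $Y$, inducing the topology of $Y$, such that
\[
\lim_{t\to T}\ \sup_{x,x'\in X}\big|d_t(x,x')-d_Y(\pi(x),\pi(x'))\big|=0 .
\]
In particular the limit in (a) is $(Y,d_Y)$, and all fibers shrink uniformly to points.

(c). Suppose in addition that $\pi$ is bimeromorphic, with exceptional set $E$. Let $d^\circ$ be the length metric of the smooth limit $g(T)$ on $X\setminus E$. Then $\pi^*d_Y\le d^\circ\le\sqrt n\,\pi^*d_Y$. Hence the completion of $(X\setminus E,g(T))$ is also homeomorphic to $Y$.
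\end{theorem}

By the rationality and base point free theorems, the hypothesis of (b) holds at the first singular time whenever $[\omega_0]$ is rational; see \cite{ST2}. One expects the factor $\sqrt n$ in (c) to be $1$, which we do not prove. Below, $C$ denotes constants that may change from line to line but do not depend on time.

\begin{proof}[Proof of part (a)]\
\step{1}

We collect four known estimates. Recall that the real dimension is $2n$. By \cite[(1.3)]{Z} there is $A=A(g(0),T)$ such that
\be\label{upper}
G(z,s;x,t)\le A(t-s)^{-n}.
\ee
By \cite[Section 1]{P}, the energy $\mathcal F(s)=\int(|\nabla G|^2/G+RG)\,dV_s$ of $G=G(\cdot,s;x,t)$ satisfies $\mathcal F'\ge\mathcal F^2/n$. Since it is finite for all $s<t$, it is at most $n/(t-s)$. Thus
\be\label{fisher}
\int_X\frac{|\nabla G|^2}{G}\,dV_s\le\frac{n+\Lambda T}{t-s}.
\ee
By \cite[Corollaries 3.7, 3.8]{B1} there is $H=H(n)$ such that
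\be\label{var}
\int_X\!\int_X d_s^2\,d\nu_{x,t;s}\,d\nu_{x,t;s}\le H(t-s).
\ee
Finally, if $\Box w=0$ from time $s$ on, then $|\nabla w|^2$ and $w^2+2(t-s)|\nabla w|^2$ are subsolutions of the heat equation, by Bochner's formula. Therefore
\be\label{grad}
|\nabla w|^2(x,t)\le\int_X|\nabla w|^2(\cdot,s)\,d\nu_{x,t;s},\qquad
|\nabla w|^2(x,t)\le\frac{\sup w^2(\cdot,s)}{2(t-s)} .
\ee
For such $w$ and $\mu\in Z$, the integral $\int w\,d\mu_t$ is constant in $t$. So the first inequality shows that $W_s$ is nondecreasing in $s$.

For $s<s'<t$ we have the reproducing formula
\be\label{repro}
G(\cdot,s;x,t)=\int_XG(\cdot,s;z,s')\,d\nu_{x,t;s'}(z).
\ee
It bounds all derivatives of the left side on compact subsets of $X\times[0,s')$, uniformly in $(x,t)$. Hence every sequence $(x_i,t_i)$ with $t_i\to T$ has a convergent subsequence, and $Z$ is compact by a diagonal argument. The bounds \eqref{upper} and \eqref{var} pass to every $\mu_s$, with $T$ in place of $t$.

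\step{2}

This step uses the K\"ahler condition. Fix $(x,t)$, and for $s\le t$ define a function on $X$ by
\[
\psi(\cdot,s)=\int_s^t\ln\frac{\omega_\sigma^n}{\omega_s^n}\,d\sigma .
\]
Since $\partial_s\ln\omega_s^n=-R\le\Lambda$, we have
\[
\psi(\cdot,t)=0,\qquad \psi(\cdot,s)\le\Lambda(t-s)^2/2,\qquad \partial_s\psi=(t-s)R .
\]
The flow equation gives
\[
\ddb\psi=\int_s^t\big(\Ric(\omega_s)-\Ric(\omega_\sigma)\big)d\sigma=\omega_t-\omega_s+(t-s)\Ric(\omega_s).
\]
After taking the trace with respect to $\omega_s$, the scalar curvature cancels:
\[
(\partial_s-\Delta_{g(s)})\psi=n-\tr_{\omega_s}\omega_t .
\]
By \eqref{duh},
\be\label{trace}
\begin{aligned}
\int_s^t\!\!\int_X\tr_{\omega_\sigma}\omega_t\,d\nu_{x,t;\sigma}\,d\sigma
&=n(t-s)+\int_X\psi(\cdot,s)\,d\nu_{x,t;s}\\
&\le\big(n+\Lambda(t-s)\big)(t-s).
\end{aligned}
\ee
Thus the bound on the volume element alone controls the later metric by the earlier ones, on average against the kernel.

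\step{3}

Let $\rho=d_t(x,\cdot)$, regarded as a function independent of time. For every $\sigma$ we have $|\nabla\rho|^2_{g(\sigma)}\le\tr_{\omega_\sigma}\omega_t$ almost everywhere. Put $M(\sigma)=\int\rho\,d\nu_{x,t;\sigma}$. Then $M(\sigma)\to0$ as $\sigma\to t$. Since $\partial_\sigma(G\,dV_\sigma)=-\Delta G\,dV_\sigma$, the bound \eqref{fisher} gives
\[
|M'(\sigma)|=\Big|\int_X\langle\nabla\rho,\nabla G\rangle\,dV_\sigma\Big|
\le\Big(\int_X\tr_{\omega_\sigma}\omega_t\,d\nu_{x,t;\sigma}\Big)^{1/2}\Big(\frac{n+\Lambda T}{t-\sigma}\Big)^{1/2}.
\]
By \eqref{trace} and the Cauchy--Schwarz inequality, for $0<\tau\le t$,
\[
\int_{t-\tau}^{t-\tau/2}|M'|\,d\sigma\le(n+\Lambda T)\sqrt{\tau\ln2}.
\]
Summing over $\tau=2^{-j}(t-s)$, $j\ge0$, proves \eqref{moment}, because $\sqrt{\ln2}/(1-2^{-1/2})<3$.

For probability measures write $|\nu-\nu'|_{TV}=\sup_S|\nu(S)-\nu'(S)|$. The measure $\min(\nu,\nu')$ has mass $1-|\nu-\nu'|_{TV}$. We integrate the inequality $d_t(x,x')\le d_t(x,\cdot)+d_t(x',\cdot)$ against $\min(\nu_{x,t;s},\nu_{x',t;s})$ and obtain
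\be\label{overlap}
\big(1-|\nu_{x,t;s}-\nu_{x',t;s}|_{TV}\big)\,d_t(x,x')\le2C_0\sqrt{t-s}.
\ee

Now we insert a lower bound for the kernel. For $t>T/2$, \eqref{repro} shows that
\[
G(\cdot,0;x,t)\ge c_0:=\min_{X\times X}G(\cdot,0;\cdot,T/2)>0 .
\]
So for $s=0$ the first factor in \eqref{overlap} is at least $c_0|X|_{g(0)}$, and
\[
\operatorname{diam}(X,g(t))\le\frac{2C_0\sqrt T}{c_0\,|X|_{g(0)}},\qquad T/2<t<T .
\]
On $[0,T/2]$ the diameter is bounded by smoothness.

\step{4}

Next we prove the convergence. By \eqref{var}, for $\mu\in Z$ and $t<T$ we can pick a point $z_t(\mu)\in X$ with
\be\label{center}
\int_Xd_t^2(z_t(\mu),\cdot)\,d\mu_t\le H(T-t).
\ee
It follows that
\be\label{almost}
\big|d_t(z_t(\mu),z_t(\mu'))-W_t(\mu,\mu')\big|\le2\sqrt{H(T-t)} .
\ee
Hence $d_T=\lim_{t\to T}W_t$ is finite, and so it is a metric on $Z$. Testing with solutions of the heat equation and using the second inequality in \eqref{grad}, we also get
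\be\label{tv}
|\nu_{z_t(\mu),t;s}-\mu_s|_{TV}\le\sqrt{H(T-t)/(t-s)} .
\ee
Apply \eqref{overlap} to $z_t(\mu)$ and $z_t(\mu')$, and let $t\to T$. This gives, for every $s<T$,
\be\label{overlapT}
\big(1-|\mu_s-\mu'_s|_{TV}\big)\,d_T(\mu,\mu')\le2C_0\sqrt{T-s}.
\ee
Therefore convergence in $Z$ implies convergence for $d_T$. As $Z$ is compact, $d_T$ induces its topology. By Dini's theorem, $W_t\to d_T$ uniformly on $Z\times Z$. So by \eqref{almost} the distortion of the map $z_t:(Z,d_T)\to(X,d_t)$ tends to $0$.

Suppose $(x_i,t_i)$ converges to $\mu$. For fixed $s$, both $\nu_{x_i,t_i;s}$ and $\nu_{z_{t_i}(\mu),t_i;s}$ tend to $\mu_s$ in total variation, the latter by \eqref{tv}. Using \eqref{overlap} and then letting $s\to T$, we find
\be\label{dense}
\lim_{i\to\infty}d_{t_i}(x_i,z_{t_i}(\mu))=0 .
\ee
Every sequence with $t_i\to T$ has a convergent subsequence, so $\sup_xd_t(x,z_t(Z))\to0$. Hence the maps $z_t$ are Gromov--Hausdorff approximations with error tending to $0$.

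\step{5}

It remains to count balls, and it is enough to consider small radii. Let $\delta=T-s$ be small. By \eqref{center}, the ball $B_\mu=B(z_s(\mu),\sqrt{2H\delta},s)$ has $\mu_s$ measure at least $1/2$. By \eqref{upper} its volume is at least $\delta^n/(2A)$. On the other hand $[\omega_s]=(\delta[\omega_0]+s\alpha)/T$, so $|X|_{g(s)}\le C\delta^{n-m}$. A maximal disjoint family of the balls $B_\mu$ therefore has at most $C\delta^{-m}$ members.

If $B_\mu$ meets $B_{\mu'}$, then $W_s(\mu,\mu')\le5\sqrt{H\delta}$ by \eqref{almost}. At time $s'=s-50H\delta$ we then have $|\mu_{s'}-\mu'_{s'}|_{TV}\le1/2$ by \eqref{grad}. So \eqref{overlapT} gives $d_T(\mu,\mu')\le C\sqrt\delta$. This proves part (a).
\end{proof}

\begin{proof}[Proof of part (b)]\
\step{1}

We construct a continuous map $\Pi$ from $Z$ onto $Y$. Let $\theta=\pi^*\omega_Y$. Choose a smooth volume form $\Omega$ with $\Ric(\Omega):=-\ddb\ln\Omega=(\omega_0-\theta)/T$. As usual the flow can be written as
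\[
\omega_t=\frac{(T-t)\omega_0+t\theta}{T}+\ddb\varphi_t,\qquad \dot\varphi_t=\ln\frac{\omega_t^n}{\Omega},\qquad\varphi_0=0 .
\]
The function $F=\varphi_t+(T-t)\dot\varphi_t$ satisfies
\[
\partial_tF=-(T-t)R\le\Lambda T,\qquad \Box F=\tr_{\omega_t}\theta-n\ge-n,
\]
so it is bounded.

The form $\omega_Y$ is the restriction of smooth K\"ahler forms under finitely many local embeddings. Hence the parabolic Schwarz lemma \cite{ST1} applies: $\Box\ln\tr_{\omega_t}\theta\le C_1\tr_{\omega_t}\theta$ wherever the trace is positive. The maximum principle for $\ln\tr_{\omega_t}\theta-(C_1+1)F$ gives the well known bounds
\be\label{schwarz}
\tr_{\omega_t}\theta\le C,\qquad|\Box F|\le C .
\ee

Since $\ddot\varphi=-R\le\Lambda$, we have $\dot\varphi\le C$. Together with the bound on $F$, this shows that $\varphi$ is bounded. Moreover $\varphi_t-Ct$ decreases. So $\varphi_t$ converges pointwise to a bounded $\theta$-plurisubharmonic function $\varphi_T$, and
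\be\label{phiT}
\varphi_T\le\varphi_s+C(T-s).
\ee
The fibers of $\pi$ are compact connected analytic sets. By the maximum principle $\varphi_T$ is constant on each of them, and so is any holomorphic function defined near a fiber. We write $\varphi_T(y)$, and so on, for the value on $\pi^{-1}(y)$.

If $\eta$ is a smooth function on $Y$, then $|\Delta(\eta\circ\pi)|\le C_\eta$ by \eqref{schwarz}. By \eqref{duh},
\be\label{eta}
\Big|\eta(\pi(x))-\int_X\eta\circ\pi\,d\nu_{x,t;s}\Big|\le C_\eta(t-s).
\ee
Let $(x_i,t_i)$ converge to $\mu$, and let $y$ be a limit point of $\pi(x_i)$. By \eqref{eta}, $\pi_*\mu_s$ tends to the point mass at $y$ as $s\to T$. So $y=:\Pi(\mu)$ depends only on $\mu$, and $\pi(x_i)\to y$. The map $\Pi$ is continuous, because $\eta\circ\Pi$ is the uniform limit of the functions $\mu\mapsto\int\eta\circ\pi\,d\mu_s$. Taking $x_i$ independent of $i$ shows that $\Pi$ is onto.

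We claim that, in this situation,
\be\label{Flim}
\limsup_{i\to\infty}F(x_i,t_i)\le\varphi_T(y).
\ee
Indeed, the function in \eqref{trace} is $\psi=\varphi_t-\varphi_s-(t-s)\dot\varphi_s$, and the left side of \eqref{trace} is nonnegative. Taking $(x,t)=(x_i,t_i)$ and passing to the limit, we get
\[
\int_XF(\cdot,s)\,d\mu_s\le\int_X\varphi_T\,d\mu_s+n(T-s).
\]
By \eqref{duh} and \eqref{schwarz}, the left side of \eqref{Flim} is then at most $\int\varphi_T\,d\mu_s+C(T-s)$. As $s\to T$, the measure $\mu_s$ concentrates at $\pi^{-1}(y)$. Since $\varphi_T$ is upper semicontinuous, \eqref{Flim} follows.

\step{2}

In the next three steps we fix $y\in Y$ and show that $\Pi^{-1}(y)$ is a single point. Constants may depend on $y$.

Embed a neighborhood of $y$ as a closed analytic subset of the ball of radius $2$ in $\mathbb C^N$, with $y$ at the origin, in such a way that $\omega_Y$ has a smooth potential there. Let $\zeta$ and $\vartheta$ be the pull-backs by $\pi$ of the embedding and of the potential. Normalize $\vartheta$ so that the plurisubharmonic function
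\[
\Phi=\varphi_T+\vartheta
\]
vanishes on $\pi^{-1}(y)$. The open set $V=\{|\zeta|<1\}\subset X$ is weakly pseudoconvex. We claim that for every $k\ge1$ there is a holomorphic function $h$ on $V$ with
\be\label{peak}
h(y)=1,\qquad\int_V|h|^2e^{-k\Phi}\,\Omega\le C,
\ee
where $C$ is independent of $k$. If $Y$ is a point, then $V=X$ and $\Phi=0$, and we take $h=1$.

Otherwise we use the Ohsawa--Takegoshi--Manivel theorem in the following form. See \cite{D}, and \cite{ZZ} for singular metrics.

\smallskip
{\it Let $V_1$ be a weakly pseudoconvex K\"ahler manifold, and let $E_0\subset V_1$ be a smooth compact hypersurface with canonical section $e_0$. Give $\mathcal O(E_0)$ a smooth metric with curvature $\Theta_0$ such that $|e_0|\le e^{-\kappa}$, where $\kappa\ge1$. Let $L$ be a line bundle with a singular metric whose curvature current satisfies $\Theta_L\ge0$ and $\kappa\Theta_L\ge\Theta_0$. Then every square integrable holomorphic section $f$ of $K_{E_0}+L$ extends to a holomorphic section $\tilde f$ of $K_{V_1}+E_0+L$ with $\int_{V_1}|\tilde f|^2\le C(\kappa)\int_{E_0}|f|^2$.}
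\smallskip

We find $E_0$ by the tie breaking argument of Kawamata and Shokurov. By Hironaka's theorem there is a composition $p:X_1\to X$ of blow-ups, with smooth centers over $\pi^{-1}(y)$, with the following properties. The maximal ideal of $y$ pulls back to $\mathcal O(-\sum a_jE_j)$, with all $a_j>0$ and $\sum E_j$ a simple normal crossing divisor. Also $K_{X_1}=p^*K_X+\sum b_jE_j$, where $b_j\ge0$, and $b_j>0$ only if $p(E_j)$ has codimension at least two.

Let $e_j$ be the canonical section of $\mathcal O(E_j)$. These bundles carry smooth metrics, with curvature forms $\Theta_j$, such that
\[
\omega'=p^*\omega_0/T-\sum\epsilon_j\Theta_j>0
\]
for a nonempty open set of vectors $(\epsilon_j)$ with $0<\epsilon_j<1$. For a generic such vector the minimum
\[
\lambda=\min_j\,(1+b_j-\epsilon_j)/a_j>0
\]
is attained at just one index, say $j=0$. The numbers $c_j=\lambda a_j+\epsilon_j-b_j$ then equal $1$ for $j=0$ and are less than $1$ for $j\ne0$. Fix $\kappa\ge1$ with $\kappa\omega'\ge\Theta_0$, and multiply the metric of $\mathcal O(E_0)$ by a constant so that $|e_0|\le e^{-\kappa}$.

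On $V_1=p^{-1}(V)$ consider the singular volume form
\[
\Xi=p^*\big(|\zeta|^{-2\lambda}e^{-\vartheta/T}\Omega\big)\prod|e_j|^{-2\epsilon_j}.
\]
It equals $\prod|e_j|^{-2c_j}$ times a smooth positive volume form. Away from the divisors,
\[
\Ric(\Xi)=\omega'+\lambda\,p^*\ddb\ln|\zeta|^2\ge\omega' .
\]
Since $\lambda a_0+\epsilon_0=1+b_0\ge1$, we also have $p^*\Omega\le C|e_0|^2\,\Xi$.

The divisor $D=-\sum_{j\ne0}\lfloor c_j\rfloor E_j$ is effective, and it only contains components with $b_j>0$. Let $L=D-K_{V_1}-E_0$. Give $L$ the metric for which the canonical section $e_D$ of $\mathcal O(D)=K_{V_1}+E_0+L$ has squared norm $|e_0|^2e^{-k\Phi\circ p}\,\Xi$. The local weight of this metric is a smooth function plus
\[
k\,\Phi\circ p+\sum_{j\ne0}(c_j-\lfloor c_j\rfloor)\ln|e_j|^2 ,
\]
and its curvature current is at least $\omega'$. The coefficients $c_j-\lfloor c_j\rfloor$ lie in $[0,1)$, and $\Phi\circ p=0$ on $E_0$. So $f=e_D|_{E_0}$ has a finite norm which does not depend on $k$.

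Let $\tilde f$ be the extension of $f$. The function $\tilde f/e_D$ has poles only along $D$, and $p(D)$ has codimension at least two. Hence $\tilde f/e_D=h\circ p$ for a holomorphic function $h$ on $V$. It equals $1$ at generic points of $E_0$, so $h(y)=1$. The bound for $\tilde f$, together with $p^*\Omega\le C|e_0|^2\Xi$, gives \eqref{peak}.

\step{3}

Let $s$ be close to $T$ and put $k=1/(T-s)$. On $V$ consider the measure
\[
dv=e^{-k(F(\cdot,s)+\vartheta)}\omega_s^n=e^{-k(\varphi_s+\vartheta)}\Omega .
\]
Let $\|\cdot\|$ be the norm of $L^2(V,dv)$, and let $\mathcal H$ be the closed subspace of holomorphic functions. By \eqref{phiT}, the function in \eqref{peak} satisfies $\|h\|\le C$.

We prove the following mean value inequality. Suppose $\Pi(\mu)=y$ and $\mu_s(B)\ge1/2$. Then every $u\in\mathcal H$ with $\|u\|\le1$ satisfies
\be\label{mean}
|u(y)|^4\le Ck^{2n}a,\qquad\text{where}\quad a=\int_{B\cap V}|u|^2dv+e^{-k}.
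\ee

Let $V'=\{|\zeta|<1/2\}$. Since $dv\ge e^{-Ck}\Omega$, the mean value property in fixed coordinate balls gives $|u|^2\le e^{Ck}$ on $\overline{V'}$. Hence we can choose a smooth function $\eta\ge0$ on $Y$, independent of $k$ and $u$, such that $\eta(y)=0$ and
\[
w:=\ln|u|^2-k(F+\vartheta+\eta\circ\pi)\le-k\qquad\text{on }\partial V'\times[s,T).
\]
Where $u\ne0$, the function $\ln|u|^2$ is pluriharmonic and independent of time. So $\Box w\le Ck$ there, by \eqref{schwarz}.

Let $w_0=\max(w(\cdot,s),-k)$ on $V'$ and $w_0=-k$ elsewhere. This function is continuous on $X$. Since $k(t-s)\le1$, the maximum principle on $\overline{V'}$ gives
\[
w(x,t)\le\int_Xw_0\,d\nu_{x,t;s}+C,\qquad x\in V',\quad s<t<T .
\]
Apply this to a sequence $(x_i,t_i)$ converging to $\mu$. Then $u(x_i)\to u(y)$ and $\eta(\pi(x_i))\to0$. By \eqref{Flim}, $\limsup(F(x_i,t_i)+\vartheta(x_i))\le\Phi(y)=0$. Therefore
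\be\label{logmean}
\ln|u(y)|^2\le\int_Xw_0\,d\mu_s+C .
\ee

The kernel bound \eqref{upper} shows that
\[
e^{w_0}d\mu_s\le Ck^n\,1_V|u|^2dv+e^{-k}d\mu_s .
\]
Hence $\int\exp(w_0-1_B\ln a)\,d\mu_s\le Ck^n$. Using Jensen's inequality and $a\le2$, we obtain
\[
\int_Xw_0\,d\mu_s\le\mu_s(B)\ln a+\ln(Ck^n)\le\tfrac12\ln a+\ln(2Ck^n).
\]
With \eqref{logmean} this proves \eqref{mean}.

\step{4}

Let $P$ be the orthogonal projection of $L^2(V,dv)$ onto $\mathcal H$. We need an estimate of Agmon type for $P$; compare \cite{De}. The measure $dv$ was chosen so that
\[
\Ric(dv)=k(\theta+\ddb\varphi_s)+(\omega_0-\theta)/T=k\,\omega_s .
\]
H\"ormander's $L^2$ estimate on the weakly pseudoconvex K\"ahler manifold $V$ (see \cite{D}) therefore says that, for $\xi\in L^2(V,dv)$,
\[
\|\xi-P\xi\|^2\le k^{-1}\int_V|\bar\partial\xi|^2_{\omega_s}\,dv .
\]
Let $r$ be a real function on $X$ that is $1$-Lipschitz for $g(s)$, and let $q=e^{\sqrt k\,r/2}$. It follows that
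\be\label{half}
\|\xi-P\xi\|\le\tfrac12\|\xi\|\qquad\text{for }\xi\in q\mathcal H\ \text{ and for }\xi\in q^{-1}\mathcal H .
\ee
We claim that
\be\label{agmon}
\|qP\xi\|\le2\|q\xi\|\qquad\text{for all }\xi\in L^2(V,dv).
\ee
Put $\xi_1=qP\xi$, which we may assume is not zero. The operator $u\mapsto P(q^{-1}u)$ on $\mathcal H$ is self-adjoint and bounded below by $\min q^{-1}>0$, so it is invertible. Thus there is $u\in\mathcal H$ such that $\xi_2=q^{-1}u$ satisfies $P\xi_2=P\xi_1$. By \eqref{half}, $\|P\xi_1\|^2\ge\frac34\|\xi_j\|^2$ for $j=1,2$. In particular $\xi_2\neq0$, and
\[
|\langle\xi_1,\xi_2\rangle|\ge\|P\xi_1\|^2-\tfrac14\|\xi_1\|\|\xi_2\|\ge\tfrac12\|\xi_1\|\|\xi_2\| .
\]
On the other hand $\langle\xi_1,\xi_2\rangle=\langle P\xi,u\rangle=\langle\xi,u\rangle=\langle q\xi,\xi_2\rangle$. This proves \eqref{agmon}.

Now suppose $\Pi(\mu)=\Pi(\mu')=y$ and $d_T(\mu,\mu')=5\ell>0$. Let $z=z_s(\mu)$ and $z'=z_s(\mu')$. For $s$ close to $T$, \eqref{almost} and \eqref{center} give
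\[
d_s(z,z')\ge4\ell,\qquad\mu_s(B(z,\ell,s))\ge\tfrac12,\qquad\mu'_s(B(z',\ell,s))\ge\tfrac12 .
\]
With $S=B(z,2\ell,s)$, we split the function of Step 2 as
\[
h=h_1+h_2,\qquad h_1=P(1_Sh),\quad h_2=P(1_{X\setminus S}h).
\]
Both pieces have norm at most $C$. Apply \eqref{agmon} with $r=d_s(\cdot,S)$ and with $r=d_s(\cdot,X\setminus S)$. This yields
\[
\int_{B(z',\ell,s)\cap V}|h_1|^2dv+\int_{B(z,\ell,s)\cap V}|h_2|^2dv\le Ce^{-\ell\sqrt k}.
\]
We use \eqref{mean} with $\mu'$ for $h_1/C$, and with $\mu$ for $h_2/C$. The result is
\[
|h_1(y)|^4+|h_2(y)|^4\le Ck^{2n}\big(e^{-\ell\sqrt k}+e^{-k}\big).
\]
The right side tends to $0$ as $s\to T$, whereas $h_1(y)+h_2(y)=1$. This contradiction shows that $\Pi$ is injective.

Since $Z$ is compact, $\Pi$ is a homeomorphism. Let $d_Y$ be the metric on $Y$ that makes it an isometry. If $(x_i,t_i)$ and $(x_i',t_i)$ converge to $\mu$ and $\mu'$, then by \eqref{almost}, \eqref{dense} and Step 1,
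\[
\lim d_{t_i}(x_i,x'_i)=d_T(\mu,\mu')=\lim d_Y(\pi(x_i),\pi(x_i')).
\]
Any two sequences with $t_i\to T$ converge after passing to a subsequence. The uniform convergence in part (b) follows.
\end{proof}

\begin{proof}[Proof of part (c)]
On $X^\circ=X\setminus E$ the form $\theta$ is K\"ahler, and we have $\theta\le C\omega_t$ and $\omega_t^n\le C\Omega$. As is well known (see \cite{TZ}, \cite{T}), $\omega_t$ converges locally smoothly on $X^\circ$ to a K\"ahler form $\omega_T$. Lengths of curves in $X^\circ$ converge, so $\pi^*d_Y\le d^\circ$.

For the other inequality fix $x_1,x_2\in X^\circ$, and let $\rho=\min(d^\circ(x_1,\cdot),d^\circ(x_1,x_2))$. On $X^\circ$ we have $|\nabla\rho|^2_{g(\sigma)}\le\tr_{\omega_\sigma}\omega_T$. This trace is integrable by Fatou's lemma, since $\int\omega_t\wedge\omega_\sigma^{n-1}$ is bounded. As $\rho$ is bounded and $E$ is a proper analytic subset, $\rho\in W^{1,2}(X)$.

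For $s<s'<t<T$ set
\[
w(x,t)=\frac1{s'-s}\int_s^{s'}\!\!\int_X\rho\,d\nu_{x,t;\sigma}\,d\sigma .
\]
The first inequality in \eqref{grad} extends to $W^{1,2}$ data by approximation. Hence
\[
|\nabla w|^2(x,t)\le\frac1{s'-s}\int_s^{s'}\!\!\int_{X^\circ}\tr_{\omega_\sigma}\omega_T\,d\nu_{x,t;\sigma}\,d\sigma .
\]
As $t\to T$, the function $(\tr_{\omega_\sigma}\omega_T-\tr_{\omega_\sigma}\omega_t)^+$ tends to $0$ in $L^1(X^\circ\times[s,s'])$ by dominated convergence. The kernel stays bounded there by \eqref{upper}. So \eqref{trace} gives
\[
\limsup_{t\to T}\ \sup_X|\nabla w|^2(\cdot,t)\le\big(n+\Lambda(T-s)\big)\frac{T-s}{s'-s}.
\]

For $j=1,2$, the fiber through $x_j$ is a single point, and $\rho$ is continuous at that point. So \eqref{eta} shows that $w(x_j,t)\to\rho(x_j)$ as $s\to T$, uniformly in $s'$ and $t$. We now let $t\to T$, then $s'\to T$, and then $s\to T$. By part (b),
\[
d^\circ(x_1,x_2)=\rho(x_2)-\rho(x_1)\le\sqrt n\;d_Y(\pi(x_1),\pi(x_2)).
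\]
Since $\pi(X^\circ)$ is dense in $Y$, the statement on the completion follows.
\end{proof}

\end{document}
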